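\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}

\begin{document}
\title{Longest increasing paths through random words:\\ few near-optimal paths, and words that beat a random word}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study longest increasing paths through the matches $\{(i,j):X_i=Y_j\}$ of two independent i.i.d.\ words, that is, their longest common subsequences. We prove two results for every alphabet, every letter distribution and every ratio of lengths outside the flat edges. No regularity of the limiting shape is assumed.

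First, the paths within $O(\log m)$ of the optimum visit only $m^{o(1)}$ points of each row. As a consequence, for almost every ratio, the mean falls short of its linear limit by more than any multiple of $\log m$. Second, some periodic word has asymptotically longer common subsequences with a random word than another random word does. Bukh and Cox had observed this in computer experiments.
\end{abstract}

\section{Introduction}

Hammersley \cite{Ha} recast Ulam's problem as the search for a longest increasing path through a Poisson point process. The lattice version, in which each site is present independently, was solved by Sepp\"al\"ainen \cite{Se}. Basdevant and Gerin \cite{BG} showed that both models stay solvable when successive points of the path must be separated by gaps. Their tool is a dilatation whose holes are filled with fresh points, and it yields explicit limiting shapes and Tracy--Widom fluctuations.

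The lattice model with gaps $(1,1)$ is also called the Bernoulli matching model \cite{MN}, because it is a solvable substitute for an older problem. Take two independent random words and declare $(i,j)$ present when $X_i=Y_j$. The longest increasing path is then the longest common subsequence of the two words. Only $m+n$ independent variables lie behind the $mn$ sites, and no coupling with a solvable model is known. Recent progress on the regularity of limiting shapes \cite{OA,JRS} concerns independent weights and does not cover this case.

This article deals with the original problem for words. Insertion of fresh letters plays the part that the dilatation plays in \cite{BG}. Our results are the following.

\subsubsection*{The model}

Fix an alphabet of $q\ge2$ letters and a probability $p$ on it which charges every letter. A \emph{random word} always means a word whose letters are i.i.d.\ with law $p$. Let $X,Y$ be independent infinite random words, and write $X(a,b]=X_{a+1}\cdots X_b$. Let $L(u,v)$ be the length of a longest common subsequence of $u$ and $v$, and put
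$$
L_{(m,n)}=L(X(0,m],Y(0,n]),\qquad \ell(m,n)=\E L_{(m,n)} .
$$
By superadditivity, $g(x,y)=\lim_{t\to\infty} \ell(\lf tx\rf,\lf ty\rf)/t$ exists and $\ell\le g$. The function $g$ is symmetric, concave and homogeneous. It is non-decreasing and $1$-Lipschitz in each variable. We set $G(\theta)=g(1,\theta)$. The value $\gamma=G(1)$ is the Chv\'atal--Sankoff constant \cite{CS}, and it is unknown even for fair bits.

\begin{theo}[Alexander \cite{Al}]
For $m\ge2$ we have $\gamma m-C\sqrt{m\log m}\le \ell(m,m)\le\gamma m$.
\end{theo}

As in the discrete models of \cite{BG}, the shape has flat edges. We shall see that $G(\theta)=\min\{1,\theta\}$ exactly when $\theta$ lies outside
$$
\C=(1/q,\,q).
$$

\subsubsection*{Near-optimal paths}

The \emph{deficit} of a point $(t,s)$ of $[0,m]\times[0,n]$ is the price of forcing the path through it:
$$
D(t,s)=L_{(m,n)}-L(X(0,t],Y(0,s])-L(X(t,m],Y(s,n]) .
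$$
We call $t$ the \emph{row} of the point. Ties are abundant: if $n/m\to\theta>q$, then $X(0,m]$ embeds in $Y(0,n]$ with room to spare, and each row has about $(\theta-q)m$ points of deficit zero. Inside $\C$ the picture is the opposite.

\begin{theo}\label{th:thin}
Let $\Theta\subset\C$ be compact and let $\eps,B>0$. For $m$ large enough and $n/m\in\Theta$, with probability at least $1-m^{-B}$,
$$
\#\{s:\ D(t,s)\le B\log m\}\le m^{\eps}\qquad\text{for every }0<t<m .
$$
\end{theo}

Houdr\'e and Matzinger \cite{HM} proved that optimal paths have a moderate slope in most windows. Confining them within $o(m)$ of the diagonal requires strict concavity of $G$, which is open. (See \cite{LMV} for the spread of optimal paths when the two words are related.) To our knowledge, even the bound $o(m^2)$ on the number of points of deficit zero was not known. Theorem \ref{th:thin} gives $m^{1+o(1)}$.

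The theorem also bounds the speed of convergence from below.

\begin{coro}\label{cor:speed}
Let $\theta\in\C$ satisfy $2G(\theta)-G(\theta+\phi)-G(\theta-\phi)=O(|\phi|^{1+\alpha})$ for some $\alpha>0$. By concavity this holds for almost every $\theta$. Then
$$
\frac{mG(\theta)-\ell(m,\lf\theta m\rf)}{\log m}\longrightarrow+\infty .
$$
\end{coro}

\subsubsection*{Words that beat a random word}

For a finite word $w$, let $w^{(m)}$ consist of the first $m$ letters of $www\cdots$, and let
$$
G_w(\theta)=\lim_{m\to\infty}\tfrac1m\,\E L\big(w^{(m)},Y(0,\lf\theta m\rf]\big).
$$
It is natural to expect that a random word is best matched by a word with the same law (see the discussion in \cite[Sec.~1.2]{AHM}). However, the computer experiments of Bukh and Cox \cite{BC} produced periodic words that do better. We prove that such words always exist.

\begin{theo}\label{th:periodic}
For every $q\ge2$, every $p$ and every $\theta\in\C$, there is a finite word $w$ with $G_w(\theta)>G(\theta)$. In particular $\sup_wG_w(1)>\gamma$.
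\end{theo}

No such word exists for $\theta\notin\C$, since $G(\theta)$ is then maximal. The proof needs no numerical information on $G$. It shows that a random word is improved by breaking its long runs.

\begin{prop}\label{prop:runs}
Let $\Theta\subset\C$ be compact. There is $c>0$ such that the following holds for $m$ large. By resampling some runs of logarithmic length in $X(0,m]$, independently of $Y$, one obtains a word $X^*$ with
$$
\E L(X^*,Y(0,n])\ge g(m,n)+cm^{4/5}\qquad\text{whenever }n/m\in\Theta .
$$
\end{prop}

The idea that a long run is a poor piece of word is due to Amsalu, Houdr\'e and Matzinger \cite{AHM}. They add runs artificially, of length greater than the square root of their spacing, and they assume a differentiability property of $G$. The runs that occur naturally are only logarithmic in their spacing. An optimal path could then make a detour to match each of them with a rare factor of $Y$. Theorem \ref{th:thin} rules this out.

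\subsubsection*{Method and limits}

The key step is Proposition \ref{prop:cheap}: two random words can be coupled so that the gain in $L$ is an arbitrarily large multiple of their mutual information. We prove it by inserting rare favourable pairs of words along an optimal path. The use of the entropy of the insertion places goes back to Kesten's pattern theorem \cite{Ke}. The detection of rare favourable regions along a path is inspired by Junk and Lacoin \cite{JL}.

Our results fall short of what is known in the solvable models. The simulations of \cite{BC} suggest that $\gamma m-\ell(m,m)$ has order $m^{1/3}$. We prove neither a polynomial lower bound nor strict concavity, and Corollary \ref{cor:speed} covers $\theta=1$ only under its regularity hypothesis.

\section{Proofs for near-optimal paths}

Constants $c,C>0$ may change from line to line. They depend on the fixed parameters, but never on the lengths of the words.

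\subsection{Preliminary results}

The function $L$ is superadditive under concatenation. Changing, inserting or deleting a letter changes it by at most $1$, and an insertion never decreases it.

We use McDiarmid's inequality \cite{McD}. Let $f$ be a function of $s$ independent letters which varies by at most $1$ when one letter is changed. Then $\E e^{\beta(f-\E f)}\le e^{\beta^2s/8}$ for all real $\beta$. Hence $\P(\pm(f-\E f)\ge x)\le e^{-2x^2/s}$, and the maximum of $N$ such centred variables has mean at most $\sqrt{s\log N/2}$.

For $z=(x,y)$ we write $|z|=x+y$ and call $y/x\in[0,\infty]$ the \emph{slope} of $z$. We need the following weak form of Alexander's bound, in all directions.

\begin{lem}\label{lem:rate}
For every $z\in\mathbb Z_{\ge0}^2$ we have $g(z)-\ell(z)\le C|z|^{3/4}$.
\end{lem}
\begin{proof}
Put $s=|z|\ge1$ and $b=\lceil s^{2/3}\rceil$. Let $\hat\ell$ be the least concave majorant of $\ell$ on the segment $\{|z'|=b\}$. The value $\hat\ell(bz/s)$ is obtained by interpolating $\ell$ between two lattice points. Concatenating copies of these two rectangles gives $\ell(z)\ge(s/b)\hat\ell(bz/s)-2b$.

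Conversely, let $t$ be an integer. Draw a longest common subsequence of the rectangle $tbz$ along a lattice path with unit steps, and cut this path into $J=ts$ pieces of $b$ steps. Each cut destroys at most one match. There are at most $(b+1)^J$ possible sequences of cuts. For each of them, the sum of the values of $L$ on the pieces has mean at most $J\hat\ell(bz/s)$. Therefore
$$
\ell(tbz)\le J\Big(\hat\ell(bz/s)+1+\sqrt{b\log(b+1)/2}\Big).
$$
Divide by $tb$, let $t\to\infty$, and compare with the first bound.
\end{proof}

A linear form $h$ \emph{supports} $g$ at $z$ if $h\ge g$ and $h(z)=g(z)$.

\begin{lem}[Flat edges]\label{lem:edge}
\begin{enumerate}
\item[(i)] We have $G(\theta)=\min\{1,\theta\}$ outside $\C$ and $G(\theta)<\min\{1,\theta\}$ on $\C$. On $\C$ the one-sided derivatives of $G$ lie in $(0,1)$. They tend to $0$ at $q$ and to $1$ at $1/q$.
\item[(ii)] If the slope of $z$ is in $\C$ and that of $z'\neq0$ is not, then $g(z+z')>g(z)+g(z')$.
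\item[(iii)] For every compact $\Theta\subset\C$ there are a compact $\Theta'\subset\C$ and $c>0$ with the following property. If $h$ supports $g$ at a vector with slope in $\Theta$, and the slope of $z'$ is not in $\Theta'$, then $(h-g)(z')\ge c|z'|$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Embed $X$ greedily in $Y$. The numbers of letters of $Y$ used by the successive letters of $X$ are i.i.d.\ with mean $\sum_ap_a/p_a=q$. Hence $G(q)=1$.

Let $\theta<q$. For $\delta$ small, Chernoff's bound shows that a random word of length $\lceil(1-\delta)m\rceil$ embeds in $Y(0,\lf\theta m\rf]$ with probability at most $e^{-cm}$, where $c$ does not depend on $\delta$. A union bound over the sets of deleted letters gives $G(\theta)\le1-\delta$ for $\delta$ small enough.

Now take two letters $0,1$ and embed $X$ by blocks of $T+1$ letters, with one exception. If the block is $10^T$ and the next $T$ letters of $Y$ are $0^T$, drop the $1$ and match the zeros. This event has some probability $\beta>0$. It loses one match and saves at least $T+1$ letters of $Y$. The number of letters of $Y$ used by a block is a stopping time, so the blocks remain i.i.d., and $G(q-\beta)\ge1-\beta/(T+1)$. By concavity $G'(q-)\le1/(T+1)$ for all $T$, so $G'(q-)=0$. The remaining claims follow from concavity and $G(\theta)=\theta G(1/\theta)$.

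(ii) Equality would make $g$ linear on the cone spanned by $z$ and $z'$. Up to symmetry, $G$ would be affine on some $[\theta,q]$ with $\theta<q$, which contradicts (i).

(iii) The forms $h$ in question make up a compact set. By (ii), $(h-g)(z')>0$ on the compact set where $|z'|=1$ and the slope of $z'$ is outside $\C$. A positive lower bound thus holds on a neighbourhood of that set.
\end{proof}

A \emph{path} in the rectangle $(m,n)$ is a non-decreasing map $\pi:\{0,\dots,m\}\to\{0,\dots,n\}$ with $\pi(0)=0$ and $\pi(m)=n$. Its weight is the number of $t$ such that $X_t$ occurs in $Y(\pi(t-1),\pi(t)]$. The maximal weight is $L_{(m,n)}$, and the \emph{deficit} of $\pi$ is $L_{(m,n)}$ minus its weight. For $0<t<m$, $D(t,s)$ is the least deficit of a path with $\pi(t)=s$.

The \emph{crossing} of an interval of rows $I=(a,b]$ by $\pi$ is $(\pi(a),\pi(b)]$. We write
$$
z_I=(b-a,\ \pi(b)-\pi(a)),\qquad L_I=L\big(X(a,b],\,Y(\pi(a),\pi(b)]\big),
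$$
and the slope of the crossing is that of $z_I$. If $\pi$ has deficit at most $r$ and $I$ is cut into consecutive intervals $I_1,\dots,I_J$, then
\begin{equation}\label{eq:split}
L_I\le r+\sum_aL_{I_a}.
\end{equation}
The values $j_0\le\dots\le j_J$ of $\pi$ at the ends of the \emph{windows} $I_a$ form a \emph{skeleton}. The skeleton determines $z_{I_a}$ and $L_{I_a}$. The next estimate is of the type used in \cite{HM}.

\begin{lem}\label{lem:skel}
\begin{enumerate}
\item[(i)] Fix $j_0$ and $J$ consecutive windows of at most $K$ rows, $K\ge2$. There are at most $(CK)^J$ skeletons with $j_J-j_0\le qJK$. With probability at least $1-e^{-J}$, all of them satisfy $\sum_aL_{I_a}\le\sum_ag(z_{I_a})+CJ\sqrt{K\log K}$.
\item[(ii)] Let $n\le qm$ and $K\to\infty$ with $K\le\sqrt m$. Cut $(0,m]$ into windows of $K$ rows, the first and last being possibly shorter. Let $h\ge g$ be linear with $h(m,n)\le g(m,n)+1$. For any choice of optimal path, $\E\sum_a(h-g)(z_{I_a})=o(m)$, uniformly in all these choices.
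\end{enumerate}
\end{lem}
\begin{proof}
(i) There are $\binom{qJK+J}{J}$ skeletons. For each of them the sum depends on at most $(1+q)JK$ letters and has mean at most $\sum_a g(z_{I_a})$. Apply McDiarmid's inequality and a union bound.

(ii) The sum is at most $m+1$. On the event in (i) it is at most $g(m,n)+1-L_{(m,n)}+CJ\sqrt{K\log K}$. Take expectations and use Lemma \ref{lem:rate}.
\end{proof}

\subsection{Insertion along an optimal path}

\begin{prop}[Cheap couplings]\label{prop:cheap}
Let $\Theta\subset\C$ be compact and $\lambda>0$. There is $\eta>0$ such that, for $K$ large and $K'/K\in\Theta$, there is a coupling $Q$ of two random words of lengths $K$ and $K'$ with
$$
\E_QL\ge g(K,K')+\eta K\qquad\text{and}\qquad Q\big(\rho>e^{\lambda\eta K}\big)=o(1).
$$
Here $\rho$ is the density of $Q$ with respect to the independent coupling, and $o(1)$ is uniform in $K'$ as $K\to\infty$.
\end{prop}

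For $\theta\in\C$, a \emph{$\theta$-pair} is a coupling $(U,V)$ of two random words of lengths $m\ge1$ and $n\le\theta m$. Its \emph{gain} is $\E L(U,V)-mG(\theta)$ and its \emph{cost} is the mutual information $I(U;V)$. When independent $\theta$-pairs are concatenated, costs add and gains are superadditive. Let $\lambda(\theta)$ be the infimum of cost divided by gain over all $\theta$-pairs of positive gain. It is finite: take one word to be a prefix of the other, and use $G(\theta)<\min\{1,\theta\}$.

\begin{lem}\label{lem:lambda}
For every $\theta\in\C$ we have $\lambda(\theta)=0$.
\end{lem}
\begin{proof}
{\bf Reduction.} Suppose that $\theta=\alpha_1\theta_1+\alpha_2\theta_2$ is interior to a maximal interval $[\theta_1,\theta_2]$ on which $G$ is affine. By Lemma \ref{lem:edge}, $\theta_1,\theta_2\in\C$. For $i=1,2$, take $\lf\alpha_im/m_i\rf$ copies of a $\theta_i$-pair whose first word has length $m_i$. Concatenate them all and pad the first word to length $m$. The result is a $\theta$-pair whose gain is at least the sum of the gains minus $O(1)$. Thus $\lambda(\theta)\le\max_i\lambda(\theta_i)$. So we may assume that $\theta$ is not interior to any interval on which $G$ is affine.

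Suppose that $\lambda(\theta)>0$. Fix a $\theta$-pair with gain $\eta_0>0$ and cost $I_0<1.001\,\lambda(\theta)\eta_0$. Let $(U,V)$ be the concatenation of $k$ independent copies, with $k\to\infty$. Its lengths $K,K'$ and its cost $I=kI_0$ are proportional to $k$. Let $\mathcal T$ be the set of pairs of words at which its density with respect to the independent coupling is at least $e^{I/2}$. By the law of large numbers $\P((U,V)\in\mathcal T)\to1$. Under the independent coupling, $\mathcal T$ has probability at most $e^{-I/2}$. Put
$$
b=\lf\sqrt K\rf,\quad J=\lceil e^{I/20}/b\rceil,\quad N=Jb,\quad N'=\lf\theta N\rf,\quad M=\lf N^{4/5}\rf .
$$
In this proof $X$ and $Y$ are truncated to lengths $N$ and $N'$.

\medskip\noindent{\bf The insertion.} Fix an optimal path and cut the rows into $J$ windows of $b$ rows. Let $n_a$ be the length of the crossing of window $a$, and let $h$ support $g$ at $(1,\theta)$. By our assumption on $\theta$, $h-g$ is positive at all slopes on one side of $\theta$, say above $\theta$ (the other case is the same). So for every $\delta>0$ we have
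$$
(y-\theta x)^+\le\delta|z|+C_\delta(h-g)(z)\qquad\text{for all }z=(x,y).
$$
Lemma \ref{lem:skel}(ii) gives $\E\sum_a(n_a-\theta b)^+=o(N)$. Since $\sum_a(n_a-\theta b)=O(1)$,
\begin{equation}\label{eq:tv}
\E\sum_a|n_a/N'-1/J|\to0 .
\end{equation}

Given $(X,Y)$, draw i.i.d.\ couples $(a_i,s_i)$, $i\le M$, such that $a_i$ is uniform on $\{1,\dots,J\}$ and $s_i$ is uniform on $\{1,\dots,N'\}$. By \eqref{eq:tv} and maximal coupling, we can arrange that $s_i$ lies in the crossing of window $a_i$ with overall probability $1-o(1)$. Let $(U_i,V_i)$ be copies of $(U,V)$, independent of each other and of everything else. Insert $U_i$ after letter $a_ib$ of $X$ and $V_i$ after letter $s_i$ of $Y$, breaking ties by the order of the indices. Call the resulting words $X',Y'$.

The sequence $(a_i)$ is independent of $X$, so $X'$ is a random word. Likewise $Y'$ is a random word. Thus $(X',Y')$ is a $\theta$-pair.

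\medskip\noindent{\bf The gain.} Since $M/J\to0$, with probability $1-o(1)$ the point $s_i$ lies in the crossing of window $a_i$ and no other index has chosen this window. For each such $i$, give up the at most $b$ matches of the window and align $U_i$ with $V_i$ instead. This shows that
$$
\E L(X',Y')\ge\ell(N,N')+(1-o(1))M\big(\E L(U,V)-b\big).
$$
By Lemma \ref{lem:rate} and $N^{3/4}=o(M)$, the gain of $(X',Y')$ is at least $(1-o(1))Mk\eta_0$.

\medskip\noindent{\bf The cost.} Let $S=(a_i,s_i)_{i\le M}$. Given $S$, the pair $(X',Y')$ is in bijection with $(X,Y,(U_i,V_i)_i)$. Writing $H$ for Shannon entropy, we get
\begin{equation}\label{eq:info}
I(X';Y')=MI-H(S\mid X,Y)+H(S\mid X',Y'),
\end{equation}
and $H(S\mid X,Y)\ge M\log N'$.

Let $\mathcal Z$ be the set of couples of positions at which the factors of $X'$ and $Y'$ of lengths $K$ and $K'$ form an element of $\mathcal T$. At most $4KK'M$ couples of factors meet $U_i$ and $V_i$ for a common index $i$.

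To count the others, describe a factor by the list of the origins of its letters. A factor of $X'$ of length $K$ consists of a suffix of some $U_i$, a factor of $X$ and a prefix of some $U_j$, each possibly empty. So there are at most $(N+1)(M+1)^2(K+1)^2\le N^3$ possible lists, and the same bound holds for $Y'$. Two fixed lists with no common index produce independent random words. Hence
$$
\E|\mathcal Z|\le4KK'M+N^6e^{-I/2}=N^{4/5+o(1)}.
$$

Let $P_i$ be the couple of positions of $U_i$ and $V_i$ in $X'$ and $Y'$. It takes at most $N^3$ values, and it belongs to $\mathcal Z$ with probability $1-o(1)$. Therefore
$$
H(P_i\mid X',Y')\le\log2+\log(1+\E|\mathcal Z|)+o(\log N)\le(\tfrac45+o(1))\log N .
$$
The $P_i$ determine $S$, and $\log N=I/20+o(1)$. So \eqref{eq:info} gives $I(X';Y')\le(0.99+o(1))MkI_0$. For $k$ large, the ratio of cost to gain of $(X',Y')$ is smaller than $\lambda(\theta)$, a contradiction.
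\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cheap}]
For each $\theta\in\Theta$, choose a $\theta$-pair with first length $m_\theta$, gain $\eta_\theta>0$ and cost at most $\lambda\eta_\theta/8$. Cover $\Theta$ by finitely many of the intervals $|\theta'-\theta|<\eta_\theta/(4m_\theta)$. Let $\theta'=K'/K$ lie in the interval centred at $\theta$, and put $J=\lceil4\eta K/\eta_\theta\rceil$. If $\eta$ is small enough, then for each of the finitely many centres the rectangle $(Jm_\theta,\lf\theta Jm_\theta\rf)$ fits in $(K,K')$.

Fill this rectangle with $J$ copies of the pair, and use independent letters everywhere else. By Lemma \ref{lem:rate} and the Lipschitz property of $g$,
$$
\E_QL\ge g(K,K')+J\big(\eta_\theta-2m_\theta|\theta-\theta'|\big)-CK^{3/4}\ge g(K,K')+2\eta K-CK^{3/4}.
$$
Under $Q$, $\log\rho$ is a sum of $J$ bounded i.i.d.\ variables, of total mean at most $\lambda\eta K/2+O(1)$. The law of large numbers concludes the proof.
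\end{proof}

\subsection{A covering lemma}

We now show that, among polynomially many words of logarithmic length, a typical new word finds an unusually good partner. The failure probabilities must be small enough for the union bounds of the next subsection.

\begin{lem}\label{lem:cover}
Let $\Theta\subset\C$ be compact, $\eps>0$ and $B\ge1$. There is $c>0$ such that, for $m$ large, there are an integer $K$ of order $\log m$ and a set $\Reg$ of words of length $K$ with the following properties. Let $W$ be a random word of length $K$. Call a family $(v_s)$ of words with $|v_s|/K\in\Theta$ \emph{poor} if
$$
\P\big(W\in\Reg\text{ and }L(W,v_s)\le g(K,|v_s|)+B\log m\text{ for all }s\big)\ge m^{-B}.
$$
Then $\P(W\notin\Reg)\le m^{-c}$, and any family of $N\ge m^\eps$ independent random words, with prescribed lengths in $K\Theta$, is poor with probability at most $m^{-cN}$.
\end{lem}
\begin{proof}
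Apply Proposition \ref{prop:cheap} to a compact neighbourhood of $\Theta$ in $\C$, with $\lambda=\eps/(4(B+5))$. Put $K_0=\lceil(B+5)\log m/\eta\rceil$, so that
$$
\eta K_0\ge(B+5)\log m,\qquad e^{\lambda\eta K_0}\le m^{\eps/3}.
$$
Fix an integer $A$ such that $A\ge BK_0/\log m$ for all large $m$, and let $K=AK_0$. Cut words of length $K$ into blocks $w^1,\dots,w^A$ of length $K_0$. Let $\Reg$ be the set of words $w$ such that
$$
\E L(w^a,Y(0,j])\ge g(K_0,j)-A^{-1}\log m\qquad\text{for all }a\le A,\ j\le qK_0 .
$$
Lemma \ref{lem:rate} and McDiarmid's inequality give $\P(W\notin\Reg)\le m^{-c}$.

\medskip\noindent{\bf Step 1.} Let $W_1,\dots,W_R$ be independent copies of $W$, with $R\ge m^{\eps/2}$. For $K'\in K\Theta$, let $\mathcal E_{K'}$ be the event that all the $W_j$ are in $\Reg$ and
\begin{equation}\label{eq:weak}
\E_V\max_jL(W_j,V)\le g(K,K')+(B+1)\log m ,
\end{equation}
where $\E_V$ averages over an independent random word $V$ of length $K'$. We claim that $\P(\mathcal E_{K'})\le m^{-2BR}$.

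Suppose not, and give $(W_j)$ its conditional law given $\mathcal E_{K'}$. The relative entropy of this law with respect to the product law is at most $2BR\log m$. By superadditivity of relative entropy, there is a block $a$ for which the law of $(W^a_j)_j$ has relative entropy at most $2BR\log m/A$.

Marton's inequality \cite{Ma} states that a law on $s$ letters, of relative entropy $H$ with respect to a product law, can be coupled to it with mean Hamming distance at most $\sqrt{sH/2}$. So we can couple $(W_j)$ with independent random words $\widetilde W_j$ of length $K_0$, in such a way that the Hamming distances between $W^a_j$ and $\widetilde W_j$ have total mean at most $R\sqrt{BK_0\log m/A}\le R\log m$.

Let $K_0'=\lf K'/A\rf$, and let $Q$ be the cheap coupling for $(K_0,K_0')$. Choose $j^*$ uniformly in $\{1,\dots,R\}$, independently. Build a word $V^*$ of length $K'$ whose $a$-th block of $K_0'$ letters is drawn from $Q(\cdot\mid\widetilde W_{j^*})$, and whose other letters are fresh. Aligning block by block and using the definition of $\Reg$, we get
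\begin{equation}\label{eq:planted}
\E L(W_{j^*},V^*)\ge Ag(K_0,K_0')+\eta K_0-2\log m\ge g(K,K')-A+(B+3)\log m .
\end{equation}

Given all the $W_j$ and $\widetilde W_j$, the $a$-th block of $V^*$ has density $f=R^{-1}\sum_j\rho(\widetilde W_j,\cdot)$ with respect to the law of a random word. Split $\rho$ at the level $m^{\eps/3}$ and bound the variance of the lower part. This is Wyner's soft covering argument \cite{Wy}, and it gives
$$
\E\|f-1\|_1\le2Q(\rho>m^{\eps/3})+\sqrt{m^{\eps/3}/R}=o(1).
$$
Since $L\le K$, the left side of \eqref{eq:planted} is therefore at most $\E\,\E_V\max_jL(W_j,V)+o(K)$. This contradicts \eqref{eq:weak} and proves the claim.

\medskip\noindent{\bf Step 2.} Return to independent $W_j$. If they are all in $\Reg$ and no event $\mathcal E_{K'}$ occurs, McDiarmid's inequality in $V$ gives, for every $K'\in K\Theta$,
$$
\P_V\big(\max_jL(W_j,V)\le g(K,K')+B\log m\big)\le e^{-2(\log m)^2/K'}\le m^{-c_1}.
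$$
Let $V_1,\dots,V_N$ be the family in the statement. Consider the event that $W_j\in\Reg$ and $L(W_j,V_s)\le g(K,|V_s|)+B\log m$ for all $j$ and $s$. Conditioning on the $V_s$ for a lower bound on its probability, and on the $W_j$ for an upper bound, we obtain
$$
m^{-BR}\,\P\big((V_s)\text{ is poor}\big)\le qK\,m^{-2BR}+m^{-c_1N}.
$$
Take $R=\lf c_1N/(2B)\rf$.
\end{proof}

\subsection{Proof of Theorem \ref{th:thin}}

We may assume that $B\ge1$ and $\eps<1/2$, and it is enough to prove the bound $m^{3\eps}$. Call a path \emph{near-optimal} if its deficit is at most $r=B\log m$. Each of the four statements below fails with probability $O(m^{-B-1})$, once the previous ones are granted.

\medskip\noindent{\bf Step 1.} \emph{There is a compact $\Theta_1\subset\C$ such that near-optimal paths cross every interval of at least $m^\eps$ rows with a slope in $\Theta_1$.}

By Lemma \ref{lem:rate} and a union bound, we may assume that
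\begin{equation}\label{eq:all}
|L(u,v)-g(|u|,|v|)|\le C\max\{|u|+|v|,\,m^\eps\}^{3/4}
\end{equation}
for all factors $u$ of $X(0,m]$ and $v$ of $Y(0,n]$. Let $I'\subset I$ with $|I'|\ge\max\{|I|^{4/5},m^\eps\}$. Suppose that a near-optimal path crosses $I$ with a slope in a compact $\Theta_0\subset\C$, and let $h$ support $g$ at $z_I$. Cut $I$ into $I'$ and the two remaining intervals. By \eqref{eq:split}, \eqref{eq:all} and $h\ge g$,
$$
(h-g)(z_{I'})\le C|I|^{3/4}=o(|I'|).
$$
By Lemma \ref{lem:edge}(iii), the slope of $z_{I'}$ is in $\Theta_0'$. Any interval of at least $m^\eps$ rows is reached from $(0,m]$ by a bounded number of such steps, which proves the statement.

\medskip
Apply Lemma \ref{lem:cover} with $\Theta_2=\Theta_1'$, $\eps$ and $B'=B+4$. This defines $K$, $\Reg$ and poor families. Let $J=\lceil m^\eps\rceil$. A \emph{strip} is an interval of $JK$ rows, cut into $J$ windows of $K$ rows. By Step 1, the skeleton of a near-optimal path in a strip satisfies $j_J-j_0\le qJK$. There are at most $(n+1)(CK)^J$ such skeletons per strip.

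A crossing $(i,j]$ of a window $I$ is \emph{good} if
$$
X(I)\in\Reg,\qquad (j-i)/K\in\Theta_2,\qquad L(X(I),Y(i,j])\le g(K,j-i)+\log m .
$$

\noindent{\bf Step 2.} \emph{In every strip, every near-optimal path has at least $3J/4$ good crossings.}

Let $h$ support $g$ at the vector of the crossing of the whole strip. By \eqref{eq:split}, \eqref{eq:all} and Lemma \ref{lem:skel}(i), applied to all strips and all $j_0$,
$$
\sum_a(h-g)(z_{I_a})\le r+C(JK)^{3/4}+CJ\sqrt{K\log K}=o(JK).
$$
So at most $J/8$ crossings have a slope outside $\Theta_2$.

For a fixed skeleton the windows involve disjoint sets of letters. A crossing with slope in $\Theta_2$ fails to be good with probability at most $m^{-c}$. More than $J/8$ such failures therefore occur with probability at most $2^Jm^{-cJ/8}$. Since $\log K=o(\log m)$, this can be summed over all strips and skeletons.

\medskip\noindent{\bf Step 3.} \emph{For every window $I$ with $X(I)\in\Reg$, the words $Y(i,j]$ given by the good crossings of $I$ by near-optimal paths form a poor family.}

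Write $I=(t,t+K]$, $F(i)=L(X(0,t],Y(0,i])$ and $F'(j)=L(X(t+K,m],Y(j,n])$. For an integer $l$, let $T_l$ be the family of the words $Y(i,j]$ such that
$$
(j-i)/K\in\Theta_2\qquad\text{and}\qquad F(i)+g(K,j-i)+F'(j)\ge l-B'\log m .
$$
This family is independent of $X(I)$. If $L_{(m,n)}=l$, then every $v\in T_l$ satisfies $L(X(I),v)\le g(K,|v|)+B'\log m$. By the definition of poor families,
$$
\P\big(L_{(m,n)}=l,\ X(I)\in\Reg,\ T_l\text{ is not poor}\big)\le m^{-B'} .
$$
Sum over $l$ and $t$. The good crossings by near-optimal paths belong to $T_l$ for $l=L_{(m,n)}$, and a subfamily of a poor family is poor. This proves the statement.

\medskip\noindent{\bf Step 4.} \emph{No strip carries $2J$ near-optimal paths whose intervals $[j_0,j_J]$ are pairwise disjoint.}

Suppose that such paths exist. By Step 2, there are at least $J/2$ windows in which at least $J$ of them have a good crossing. Mark these crossings. By Step 3, the marked words of each of these windows form a poor family.

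For a fixed choice of the strip, the skeletons and the marks, the marked words are disjoint factors of $Y$, hence independent random words. By Lemma \ref{lem:cover}, all the marked families are poor with probability at most $m^{-cJ^2/2}$. The number of choices is at most
$$
m\big[(n+1)(CK)^J\big]^{2J}\,2^{2J^2}=m^{o(J^2)},
$$
so a union bound proves the statement.

\medskip\noindent{\bf Conclusion.} Let $0<t<m$, and choose a strip containing row $t$. Take a maximal family of near-optimal paths with disjoint intervals $[j_0,j_J]$. It has fewer than $2J$ members, and the interval of every near-optimal path meets one of theirs. Hence row $t$ has at most $2J(3qJK+1)\le m^{3\eps}$ points of deficit at most $r$. \qed

\subsection{Speed of convergence: proof of Corollary \ref{cor:speed}}

We first recall why $n\mapsto\ell(m,n)$ is concave. An optimal path for $Y(0,n+1]$ and an optimal path for $Y(1,n]$ must cross. Exchanging their ends at the crossing does not decrease the total weight. Taking expectations gives $2\ell(m,n)\ge\ell(m,n+1)+\ell(m,n-1)$.

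Let $n=\lf\theta m\rf$. We may assume $\alpha\le1$. The function
$$
\Delta(x)=2\ell(m,n)-\ell(m,n+x)-\ell(m,n-x)
$$
is convex and vanishes at $0$. At $x_0=\lf m^{7/8}\rf$, the hypothesis and Lemma \ref{lem:rate} give $\Delta(x_0)\le Cx_0m^{-\alpha/8}$. Thus $\Delta(x)\le C$ for $0\le x\le m^{\alpha/8}$.

Suppose that $g(m,n)-\ell(m,n)\le B\log m$ for some $B$ and infinitely many $m$. In the rectangle $(2m,2n)$, for $0\le x\le m^{\alpha/8}$,
$$
\E D(m,n+x)=\ell(2m,2n)-\ell(m,n+x)-\ell(m,n-x)\le2B\log m+C .
$$
By Markov's inequality, row $m$ contains on average at least $m^{\alpha/8}/2$ points of deficit at most $5B\log m$. This contradicts Theorem \ref{th:thin}. \qed

\section{Proofs for words that beat a random word}

\subsection{Choice of the constants}

Let $0$ be a letter of minimal probability $p_0\le1/q$. Put $k=\lf\log m/(5\log(1/p_0))\rf$, so that $p_0^k\ge m^{-1/5}$. Let $\Theta^+\subset\C$ be a compact neighbourhood of $\Theta$. Let $\Theta_1=(\Theta^+)'$ be given by Lemma \ref{lem:edge}(iii), and let $\Theta_1^+\subset\C$ be a compact neighbourhood of $\Theta_1$.

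By symmetry, $\partial_1g(x,y)=G'(x/y)$ wherever the derivative exists. By Lemma \ref{lem:edge}(i), we can therefore choose $\kappa>0$ and $\theta_-<\theta_+$ in $\C$ such that
\begin{itemize}
\item $2\kappa\le\partial_1g\le1-2\kappa$ at slopes in $\Theta_1^+$;
\item $\partial_1g\le\kappa$ at slopes at most $\theta_-$, and $\partial_1g\ge1-\kappa$ at slopes at least $\theta_+$.
\end{itemize}
Fix an integer $A_0>2/\kappa$. Then fix an integer $A>A_0$ so large that, with $\delta=A_0/A$,
$$
\Theta_2:=[(1-\delta)\theta_-,\,(1+\delta)\theta_+]\subset\C\qquad\text{and}\qquad[1-\delta,1+\delta]\cdot\Theta_1\subset\Theta_1^+ .
$$
Put $d=A_0k$ and $j=Ak$.

There is $c_0\in(0,1/4]$ such that, for $n_1/j\in\Theta_2$ and $n_2\ge0$,
\begin{equation}\label{eq:geom}
g(j+k,n_1+n_2)\ge g(j,n_1)+\min\{k,n_2/q\}+4c_0k .
\end{equation}
Indeed, by monotonicity we may assume $n_2\le qk$. By homogeneity and compactness it is then enough to check the strict inequality with $c_0=0$. Since $G$ is concave and not linear on $[0,q]$, we have $g(k,n_2)>n_2/q$ for $0<n_2<qk$, and superadditivity applies. For $n_2\in\{0,qk\}$, use Lemma \ref{lem:edge}(ii).

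\subsection{The effect of one run}

Let $n/m\in\Theta$ and $0<t<m-j-k$. Put $X^-=X(0,t]$, $X^+=X(t+j+k,m]$, and
$$
F(i)=L(X^-,Y(0,i]),\qquad F'(i)=L(X^+,Y(i,n]).
$$
For a word $w$, let
$$
\Lambda(w)=L(X^-wX^+,Y(0,n])=\max_{i\le i'}\big\{F(i)+L(w,Y(i,i'])+F'(i')\big\}.
$$
A maximizing couple $(i,i')$ is said to be \emph{optimal for $w$}. Let $W$ be an independent random word of length $2j$, and let $W_b$ be its prefix of length $b$.

\begin{lem}\label{lem:run}
There are numbers $\eps_t$ with $\sum_t\eps_t=o(m)$, uniformly in $n$, such that the following holds with probability at least $1-\eps_t$. Every couple $(i,i')$ which is optimal for $W_j0^k$ satisfies
$$
L(W_{j+k},Y(i,i'])\ge L(W_j0^k,Y(i,i'])+c_0k .
$$
\end{lem}
\begin{proof}
{\bf Optimal couples see typical letters.} Call $i$ \emph{close} if $F(i)+F'(i)\ge\Lambda(\emptyset)-2j$. If $(i,i')$ is optimal for a word $w$ with $|w|\le2j$, then $i$ is close, because
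$$
F(i)+F'(i)\ge\Lambda(w)-|w|\ge\Lambda(\emptyset)-2j .
$$
Call $i$ \emph{typical} if, for all $b\le2j$ and $0\le y\le y'\le2qj$,
\begin{equation}\label{eq:typ}
|L(W_b,Y(i,i+y])-g(b,y)|\le c_0k,
\end{equation}
and $Y(i+y,i+y']$ contains at most $p_0(y'-y)+c_0k$ zeros. Then \eqref{eq:typ} also holds for $y>2qj$, since in that range $g(b,y)=g(b,2qj)=b$. By Lemma \ref{lem:rate} and McDiarmid's inequality, $i$ fails to be typical with probability at most $m^{-c}$.

Typicality depends only on $W$ and $Y(i,i+2qj]$. Resample the latter factor. If $i$ was close, then after resampling the point $(t,i)$ has deficit at most $(2+4q)j$ for the word $X^-X^+$. This last event is independent of $W$ and of the original factor. Therefore
$$
\P(\text{some close }i\text{ is not typical})\le m^{-c}\,\E\#\{i:D(t,i)\le(2+4q)j\},
$$
where $D$ refers to the rectangle $(m-j-k,n)$. Since $j=O(\log m)$, Theorem \ref{th:thin} shows that the right side tends to $0$, uniformly in $t$.

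\medskip\noindent{\bf Two reference couples.} For $b=j\pm d$, the word $X^-W_bX^+$ is a random word whose length does not depend on $t$. Apply Lemma \ref{lem:skel}(ii) to each of the $b$ ways of cutting its rows into windows of $b$ rows, and then use Lemma \ref{lem:edge}(iii). We find that, outside events whose probabilities sum over $t$ to $o(m)$, there is a couple $(i_b,i_b+n_b)$ which is optimal for $W_b$ and satisfies $n_b/b\in\Theta_1$.

From now on, assume that these two couples exist and that all close $i$ are typical.

\medskip\noindent{\bf The slope in front of the run.} Let $(i,i')$ be optimal for $W_j0^k$. Write $i'-i=n_1+n_2$, where
$$
L(W_j0^k,Y(i,i'])=L(W_j,Y(i,i+n_1])+L(0^k,Y(i+n_1,i']).
$$
Since $F'$ is non-increasing and $\Lambda(W_j0^k)\ge\Lambda(W_j)$,
$$
F(i)+L(W_j,Y(i,i+n_1])+F'(i+n_1)\ge\Lambda(W_j)-k .
$$
Use the couple $(i,i+n_1)$ for $W_b$ and the couple $(i_b,i_b+n_b)$ for $W_j$. By \eqref{eq:typ},
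\begin{align*}
\Lambda(W_b)&\ge\Lambda(W_j)-k+g(b,n_1)-g(j,n_1)-2c_0k,\\
\Lambda(W_j)&\ge\Lambda(W_b)+g(j,n_b)-g(b,n_b)-2c_0k .
\end{align*}
Adding these inequalities gives
$$
g(b,n_1)-g(j,n_1)\le g(b,n_b)-g(j,n_b)+2k .
$$
If $n_1>(1+\delta)\theta_+j$, the choice $b=j+d$ yields $(1-\kappa)d\le(1-2\kappa)d+2k$. If $n_1<(1-\delta)\theta_-j$, the choice $b=j-d$ yields $-\kappa d\le-2\kappa d+2k$. Both contradict $\kappa d>2k$. Hence $n_1/j\in\Theta_2$.

\medskip\noindent{\bf The gain.} We have $L(0^k,Y(i+n_1,i'])\le\min\{k,n_2/q\}+c_0k$. This is trivial if $n_2\ge qk$, and otherwise it follows from typicality and $p_0\le1/q$. By \eqref{eq:typ} and \eqref{eq:geom},
\begin{align*}
L(W_j0^k,Y(i,i'])&\le g(j,n_1)+\min\{k,n_2/q\}+2c_0k\\
&\le g(j+k,n_1+n_2)-2c_0k\ \le\ L(W_{j+k},Y(i,i'])-c_0k.\qedhere
\end{align*}
\end{proof}

\subsection{Proofs of Proposition \ref{prop:runs} and Theorem \ref{th:periodic}}

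\begin{proof}[Proof of Proposition \ref{prop:runs}]
Choose a residue modulo $j+k$ uniformly at random. Consider the blocks $X(t,t+j+k]$, where $t$ is in this residue class and $0<t<m-j-k$. In every block which ends with $0^k$, resample the last $k$ letters. Let $X^*$ be the resulting word. Its construction involves neither $Y$ nor $n$.

Fix an optimal path for $X(0,m]$ and $Y(0,n]$, and keep its crossings of the blocks. Then $L(X^*,Y(0,n])-L_{(m,n)}$ is at least the sum, over the resampled blocks, of the changes of $L$ on their crossings. Each change is at least $-k$.

Condition on the event that the block at $t$ is resampled, which has probability $p_0^k/(j+k)$. Its old and new contents are then jointly distributed as $W_j0^k$ and $W_{j+k}$, independently of $X^-$, $X^+$ and $Y$. Its crossing is an optimal couple for the old content. By Lemma \ref{lem:run},
$$
\E L(X^*,Y(0,n])-\ell(m,n)\ge\frac{p_0^k}{j+k}\sum_t\big(c_0k-2k\eps_t\big)\ge cm^{4/5}.
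$$
Since $g(m,n)-\ell(m,n)\le Cm^{3/4}$ by Lemma \ref{lem:rate}, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:periodic}]
Apply Proposition \ref{prop:runs} to a compact neighbourhood of $\theta$, with $m$ large and $n=\lf\theta m\rf$. Since $X^*$ is independent of $Y$, one of its realizations $w$ satisfies
$$
\E L(w,Y(0,n])\ge g(m,n)+cm^{4/5}\ge mG(\theta)+cm^{4/5}-1>mG(\theta).
$$
By superadditivity, $G_w(\theta)\ge\E L(w,Y(0,n])/m>G(\theta)$.
\end{proof}

\end{document}
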